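\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\mm}{\mathfrak m}
\newcommand{\dd}{\mathbf d}
\newcommand{\cc}{\mathbf c}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Gin}{Gin}
\DeclareMathOperator{\cont}{cont}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}

\begin{document}

\title{Generic forms and their initial ideals in many variables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Let $K$ be an infinite field, and let $I\subset S=K[x_1,\ldots,x_n]$ be generated by $r\geq n$ generic forms of degrees $\dd=(d_1,\ldots,d_r)$, where $d_i\geq 2$. Write $s(n,\dd)$ for the socle degree of $S/I$, that is, the largest $m$ with $(S/I)_m\neq 0$. Then $s(n,\dd)+1$ is the regularity of $I$, known in polynomial system solving as the degree of regularity. Fr\"oberg \cite{F} conjectured that the Hilbert series of $S/I$ is obtained from
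\[
F_n(t)=\frac{\prod_{i=1}^r(1-t^{d_i})}{(1-t)^n}=\sum_{m\geq 0}a_mt^m
\]
by discarding all terms from the first non-positive one on.

These rings also control generic initial ideals of complete intersections. Conca, Herzog and Hibi \cite{CHH} express the Betti numbers of a generic initial ideal through the generic annihilator numbers, and they end their paper by asking how big this ideal can be for a complete intersection. For a generic complete intersection in $r$ variables, the generic annihilator numbers are the lengths of the rings $S/I$ with $n=0,\ldots,r-1$. Most of these values of $n$ are of the same order as $r$.

In this paper we prove that Fr\"oberg's prediction is asymptotically correct when the number of forms is proportional to the number of variables. Set
\[
\mu(n,\dd)=\max_{0\leq t<1}\Bigl(\frac{nt}{1-t}-\sum_{i=1}^r\frac{d_it^{d_i}}{1-t^{d_i}}\Bigr).
\]
Suppose that the degrees are bounded, that $n\leq(1-\eps)r$, and that $r\to\infty$. We show that in every characteristic
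\[
\mu(n,\dd)\leq s(n,\dd)\leq\mu(n,\dd)+o(r),
\]
see Theorems \ref{upper} and \ref{lower}. The first inequality holds for all $n<r$ and all degrees. In characteristic $0$ the second one holds for all $n<r$ as well. For instance, if $\alpha>1$, then $\lfloor\alpha n\rfloor$ generic quadrics in $n$ variables have degree of regularity
\[
\Bigl(\alpha-\frac12-\sqrt{\alpha(\alpha-1)}+o(1)\Bigr)n.
\]
We also show that $\log\dim_K(S/I)_m=\log a_m+o(r)$ in all degrees $m\leq\mu(n,\dd)-\eps r$, see Theorem \ref{hilbert}.

The formula for the degree of regularity was found by Bardet, Faug\`ere, Salvy and Yang \cite{BFSY} under the assumption that the forms are semi-regular, which for generic forms is Fr\"oberg's conjecture; see also \cite{Ko}. It underlies the usual estimates for the cost of Gr\"obner basis computations on overdetermined systems. What is new here is that its leading term holds without this assumption.

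The conjecture itself is known for $n\leq 3$ by \cite{F} and \cite{A}, and for $r=n+1$ in characteristic $0$ by \cite{S}. For forms of one degree $d$ it is known in degree $d+1$ by \cite{HL}, in degree $d+2$ if $d>2$ and up to degree $2d-1$ if $n$ is large by \cite{BDL}, and in the cases treated in \cite{N} and \cite{W}. None of these results reaches the socle degree when $r=\alpha n$. One can get upper bounds from them by taking tensor powers. For example, $16$ quadrics in $8$ variables give the bound $n/4+O(1)$ for $2n$ quadrics, whereas the true constant is $3/2-\sqrt2=0.0857\ldots$.

The upper bound is proved in the first section. The socle degree is subadditive, so after rescaling it converges to a convex function. The slope of this function measures how much a generic linear form lowers the socle degree. In Proposition \ref{key} we deduce from the slope how much a form of degree $e$ lowers it. We join $e$ copies of the ring by multilinear forms, and in each multidegree we specialize these forms differently, using the Dedekind--Mertens lemma. This gives a differential inequality for the limit function, from which the bound $\mu$ follows.

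In Section 2 we show that a smaller socle degree would contradict an elementary inequality for the values of the Hilbert series at real points. The same argument gives the Hilbert function.

In the last section we return to the generic initial ideal of a generic complete intersection. Theorem \ref{gin} determines asymptotically its pure powers, the logarithms of its generic annihilator numbers, and the degrees of most of its generators. The answers agree with the conjecture of Moreno-Soc\'ias \cite{M}. The exact conjectures of Fr\"oberg and Moreno-Soc\'ias are not proved here.

\section{An upper bound for the socle degree}

By a \emph{list} we mean a finite sequence $\dd=(d_1,\ldots,d_r)$ of integers $\geq 2$, taken up to order. We write $\dd+\dd'$ for the concatenation of two lists and $N\dd$ for $\dd$ repeated $N$ times. Thus $\rho\,(e)$ is the list of $\rho$ entries equal to $e$.

Let $0\leq n\leq r$. The tuples of forms of degrees $\dd$ in $S$ make up an affine space, on which $\dim_K(S/I)_m$ is upper semicontinuous. Some tuple generates an ideal of finite colength, so only finitely many degrees $m$ matter. Hence there is a nonempty open set on which the Hilbert function is minimal in all degrees at once. We denote the corresponding Hilbert series by $H_n(t)$ and its degree by $s(n,\dd)$. In particular $H_0(t)=1$.

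Setting the last variables equal to $0$ is a surjective linear map between such affine spaces. So on a smaller nonempty open set the restriction of the forms to $K[x_1,\ldots,x_k]$ has Hilbert series $H_k(t)$ for every $k\leq n$. We call these tuples \emph{generic}. For real $x\in[0,r]$ we set $s(x,\dd)=s(\lceil x\rceil,\dd)$.

\begin{Lemma}
\label{basic}
\begin{itemize}
\item[(a)] $s(x,\dd)$ is nondecreasing in $x$, and it does not increase when entries are added to $\dd$.
\item[(b)] $s(x+x',\dd+\dd')\leq s(x,\dd)+s(x',\dd')$.
\item[(c)] Let $R=S/I$ be defined by generic forms, and let $X\subset R$ be the ideal generated by the last $k$ variables. Then $R_m\subset X^b$ whenever $m\geq s(n-k,\dd)+b$.
\end{itemize}
\end{Lemma}

\begin{proof}
Part (a) follows by passing to quotient rings. For (b), the tensor product of the two generic rings is defined by forms of degrees $\dd+\dd'$ in $\lceil x\rceil+\lceil x'\rceil$ variables, and its socle degree is the sum of the two socle degrees. For (c), note that $(R/X)_j=0$, that is, $R_j=X_1R_{j-1}$, for $j>s(n-k,\dd)$. Apply this to $j=m,m-1,\ldots,m-b+1$.
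\end{proof}

Let $T$ be a commutative ring. For $P\in T[z]$ let $\cont(P)$ be the ideal of $T$ generated by the coefficients of $P$. The Dedekind--Mertens lemma, see for example \cite{HH}, says that if $\deg P\leq a$, then
\[
\cont(P)\cont(Q)^{a+1}=\cont(PQ)\cont(Q)^a
\]
for all $Q\in T[z]$. We use it in the following form.

\begin{Lemma}
\label{content}
Let $P_1,\ldots,P_e\in T[z]$ with $\deg P_j\leq k_j-1$, where $k_j\geq1$. Set $b_0=1$ and $b_j=b_{j-1}+k_j-1$. Then $\cont(P_1\cdots P_e)$ is generated by $b_e$ coefficients, and it contains $\prod_{j=1}^e\cont(P_j)^{b_{j-1}}$.
\end{Lemma}

\begin{proof}
We have $\deg(P_1\cdots P_j)\leq b_j-1$ for all $j$. Hence
\[
\cont(P_1\cdots P_{j-1})\cont(P_j)^{b_{j-1}}\subset\cont(P_1\cdots P_j),
\]
and the assertion follows by induction.
\end{proof}

For $e\geq 1$ and $0\leq t<1$ we set
\[
u_e(t)=\frac{et^e}{1-t^e}.
\]
The next result is the main step of the paper. Roughly, it says that if each linear form lowers the socle degree by $u_1(t)$, then each form of degree $e$ lowers it by $u_e(t)$.

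\begin{Proposition}
\label{key}
Let $1\leq\rho\leq n\leq r$ be integers, let $0<t<1$, and let $B$ be a real number such that
\[
s(n-k,\dd)\leq B-k\,u_1(t)\quad\text{for}\quad k=0,\ldots,\rho.
\]
Then for every $e\geq2$ one has
\[
s\bigl(en,\ e\dd+\rho\,(e)\bigr)\leq e(B+1)-(\rho-1)\,u_e(t).
\]
\end{Proposition}

\begin{proof}
Let $R=S/I$ be defined by generic forms of degrees $\dd$, and let $T=R^{\otimes e}$. The ring $T$ is $\mathbb Z^e$-graded and is defined by forms of degrees $e\dd$ in $en$ variables. Let $\mathcal G$ be the affine space of $\rho$-tuples $g=(g_1,\ldots,g_\rho)$ of forms of multidegree $(1,\ldots,1)$.

Let $\mathbf m=(m_1,\ldots,m_e)$ be a multidegree with $T_{\mathbf m}\neq0$ and
\begin{equation}
\label{large}
m_1+\cdots+m_e\geq e(B+1)-(\rho-1)u_e(t).
\end{equation}
We claim that $T_{\mathbf m}\subset(g)$ for some $g\in\mathcal G$. This is an open condition on $g$, and there are only finitely many such $\mathbf m$. So the claim yields one $g$ which works for all of them, and the ring $T/(g)$ then proves the proposition.

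To prove the claim, set $\omega=u_1(t)$ and $\delta_j=B-m_j$. We have $\delta_j\geq0$, because $m_j\leq s(n,\dd)\leq B$. After permuting the factors of $T$ we may assume that $\delta_1\leq\cdots\leq\delta_e$. Since $t^{-e}u_e(t)=e+u_e(t)$, inequality \eqref{large} says that
\[
\delta_1+\cdots+\delta_e\leq(\rho-t^{-e})\,u_e(t).
\]
Define positive integers by $b_0=1$ and
\[
k_j=\Bigl\lceil\frac{b_{j-1}+\delta_j}{\omega}\Bigr\rceil,\qquad b_j=b_{j-1}+k_j-1\qquad(j=1,\ldots,e).
\]
Since $1+1/\omega=1/t$, we have $b_j\leq b_{j-1}/t+\delta_j/\omega$. The numbers $t^{j-e}$ decrease with $j$, their sum is $\omega(t^{-e}-1)=e\omega/u_e(t)$, and the $\delta_j$ increase. Hence Chebyshev's sum inequality gives
\[
b_e\leq t^{-e}+\frac1\omega\sum_{j=1}^et^{j-e}\delta_j\leq t^{-e}+\frac{\delta_1+\cdots+\delta_e}{u_e(t)}\leq\rho.
\]
In particular $k_j\leq b_j\leq\rho$ for all $j$, and the hypothesis shows that
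\[
m_j-s(n-k_j,\dd)\geq k_j\omega-\delta_j\geq b_{j-1}.
\]

Let $P_j\in T[z]$ be a polynomial of degree $k_j-1$ whose coefficients are the last $k_j$ variables of the $j$th factor of $T$. By Lemma \ref{basic}(c) and Lemma \ref{content},
\[
T_{\mathbf m}=R_{m_1}\otimes\cdots\otimes R_{m_e}\subset\prod_{j=1}^e\cont(P_j)^{b_{j-1}}\subset\cont(P_1\cdots P_e).
\]
The last ideal is generated by $b_e\leq\rho$ forms of multidegree $(1,\ldots,1)$. Adding zeros to them, we obtain the required $g$.
\end{proof}

We now collect some properties of the bound. For a list $\dd$ of length $r$ and real $x\in[0,r]$ set
\[
\Psi_x(t)=x\,u_1(t)-\sum_{i=1}^ru_{d_i}(t),
\]
so that $\Psi_n(t)=tF_n'(t)/F_n(t)$. Let $v_e(t)=tu_e'(t)=e^2t^e/(1-t^e)^2$. Then
\begin{equation}
\label{derivative}
t\,\Psi_x'(t)=v_1(t)\bigl(x-\xi(t)\bigr),\quad\text{where}\quad\xi(t)=\sum_{i=1}^r\frac{v_{d_i}(t)}{v_1(t)}.
\end{equation}
One has
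\[
\frac{v_e(t)}{v_1(t)}=e^2\Bigl(\sum_{j=0}^{e-1}\cosh\bigl((j-\tfrac{e-1}2)\log t\bigr)\Bigr)^{-2}.
\]
For $e\geq2$ this function has positive derivative on $(0,1)$ and runs from $0$ to $1$. So $\xi$ is an increasing homeomorphism $[0,1)\to[0,r)$; let $\tau$ be its inverse. For $x<r$ the function $\Psi_x$ increases up to $\tau(x)$ and then decreases. Its maximum is
\[
\mu(x,\dd)=\Psi_x(\tau(x)).
\]
It is continuous in $x$ and satisfies $\mu(Nx,N\dd)=N\mu(x,\dd)$.

Furthermore,
\begin{equation}
\label{mean}
0\leq u_1(t)-u_e(t)=\frac{\sum_{j=0}^{e-1}jt^j}{\sum_{j=0}^{e-1}t^j}\leq\frac{e-1}2.
\end{equation}
If all $d_i\leq d$, this gives $0\leq\mu(x,\dd)\leq rd/2-(r-x)u_1(\tau(x))$. Therefore
\begin{equation}
\label{away}
u_1(\tau(x))\leq\frac d{2\eps}\quad\text{for}\quad x\leq(1-\eps)r.
\end{equation}

\begin{Lemma}
\label{limit}
Fix a list $\dd$ of length $r$. For $x\in[0,r]$ the limit
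\[
\varphi(x)=\lim_{N\to\infty}\frac{s(Nx,N\dd)}N=\inf_N\frac{s(Nx,N\dd)}N
\]
exists. On $[0,r)$ the function $\varphi$ is continuous, the convergence is locally uniform, and $\varphi(x)\leq\mu(x,\dd)$.
\end{Lemma}

\begin{proof}
By Lemma \ref{basic}(b) the sequence $s(Nx,N\dd)$ is subadditive, so the limit exists and equals the infimum by Fekete's lemma. Lemma \ref{basic} also shows that $\varphi$ is nondecreasing and midpoint convex. Hence it is convex, and continuous on $[0,r)$. Monotone functions which converge pointwise to a continuous function converge uniformly on compact intervals.

It remains to prove the inequality. Since $\varphi(0)=0$, we may assume that $0<x<r$ and $\varphi(x)>0$. Then the left derivative $\omega$ of $\varphi$ at $x$ is positive. For small $\eta>0$ define $t_\eta\in(0,1)$ by
\[
u_1(t_\eta)=\frac{\varphi(x)-\varphi(x-\eta)}\eta.
\]
By convexity, $\varphi(x-y)\leq\varphi(x)-y\,u_1(t_\eta)$ for $0\leq y\leq\eta$. So for large $N$ the hypothesis of Proposition \ref{key} holds for the list $N\dd$, with
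\[
n=\lceil Nx\rceil,\qquad\rho=\lfloor N\eta\rfloor,\qquad t=t_\eta,\qquad B=N\varphi(x)+o(N).
\]
We apply the proposition with $e=d_1,\ldots,d_r$ and add the results by means of Lemma \ref{basic}(b). With $M=d_1+\cdots+d_r$ this gives
\[
s\bigl(Mn,(MN+\rho)\dd\bigr)\leq M(B+1)-(\rho-1)\sum_{i=1}^ru_{d_i}(t_\eta).
\]
Dividing by $N$ and letting $N\to\infty$, we get
\[
(M+\eta)\,\varphi\Bigl(\frac{Mx}{M+\eta}\Bigr)\leq M\varphi(x)-\eta\sum_{i=1}^ru_{d_i}(t_\eta).
\]
By convexity the left side is at least $(M+\eta)\varphi(x)-\eta x\omega$. It follows that
\[
\varphi(x)\leq x\omega-\sum_{i=1}^ru_{d_i}(t_\eta).
\]
As $\eta\to0$, the number $t_\eta$ tends to the number $t$ with $u_1(t)=\omega$. Hence $\varphi(x)\leq\Psi_x(t)\leq\mu(x,\dd)$.
\end{proof}

From now on we fix $d\geq2$ and $0<\eps<1$. The symbols $o$, $O$ and $\asymp$ refer to lists of length $r\to\infty$ with all entries at most $d$. The estimates may depend on $d$, $\eps$ and $K$, and are uniform in all other data.

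\begin{Theorem}
\label{upper}
For $0\leq x\leq(1-\eps)r$ one has
\[
s(x,\dd)\leq\mu(x,\dd)+o(r).
\]
\end{Theorem}

\begin{proof}
Fix an integer $q>2d/\eps$ and set $N=\lceil r/q\rceil$. Group equal entries of $\dd$ into packets of size $N$ and delete what is left over. In this way we delete fewer than $dN$ entries, and obtain a list $N\cc$ where $\cc$ has length at most $q$.

For large $r$ we have $dN\leq\eps r/2$, so $x$ is at most $1-\eps/2$ times the length of $N\cc$. There are only finitely many possibilities for $\cc$. Hence Lemma \ref{limit} gives
\[
s(x,\dd)\leq s(x,N\cc)\leq\mu(x,N\cc)+o(r)
\]
for our fixed $q$. By \eqref{away} the maximum which defines $\mu(x,N\cc)$ is attained at a point $t$ with $u_1(t)\leq d/\eps$. By \eqref{mean} each deleted entry $e$ has $u_e(t)\leq d/\eps$. Therefore
\[
\mu(x,N\cc)\leq\mu(x,\dd)+d^2N/\eps.
\]
Since $N/r\to1/q$ and $q$ can be taken arbitrarily large, the theorem follows.
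\end{proof}

\section{Sharpness of the bound and Hilbert functions}

When the list is clear from the context, we write $s(x)$ and $\mu(x)$ for $s(x,\dd)$ and $\mu(x,\dd)$. The results of this section rest on the following comparison of $H_n$ and $F_n$ at real points.

\begin{Lemma}
\label{integral}
Let $0<a\leq b<1$, and let $n$ be an integer with $\xi(b)\leq n\leq r$. Then
\[
0\leq\log\frac{H_n(b)}{F_n(b)}\leq-r\log(1-a^2)+\int_a^b\bigl(s(\xi(t))-\mu(\xi(t))\bigr)\frac{dt}t.
\]
\end{Lemma}

\begin{proof}
Let $R$ be a standard graded algebra and $g$ a form of degree $e$. Then the Hilbert series satisfy $H_{R/gR}(t)\geq(1-t^e)H_R(t)$ for $0<t<1$. Set $E_k=\log(H_k/F_k)$. Applying this inequality to the generic forms and to the variables, we see that
\[
0\leq E_k(t)\leq E_{k-1}(t)\leq E_0(t)\leq-r\log(1-t^2)\quad\text{for}\quad 1\leq k\leq r.
\]

Now consider $E(t)=E_{\lceil\xi(t)\rceil}(t)$. This function is piecewise smooth, and its jumps are downward. Between the jumps, with $k=\lceil\xi(t)\rceil$, we have
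\[
tE'(t)=\frac{tH_k'(t)}{H_k(t)}-\Psi_k(t)\leq s(k)-\Psi_{\xi(t)}(t)=s(\xi(t))-\mu(\xi(t)).
\]
Since $E_n(b)\leq E(b)$, the assertion follows by integration from $a$ to $b$.
\end{proof}

\begin{Theorem}
\label{lower}
Let $\dd$ be any list of length $r>n$. Then
\[
s(n,\dd)\geq\mu(n,\dd)=\lim_{N\to\infty}\frac{s(Nn,N\dd)}N.
\]
In particular, if $J\subset S$ is generated by arbitrary forms of degrees $\dd$, then $(S/J)_m\neq0$ for $0\leq m\leq\mu(n,\dd)$.
\end{Theorem}

\begin{proof}
We apply Lemma \ref{integral} to the list $N\dd$, divide by $N$, and let $N\to\infty$. With $\varphi$ as in Lemma \ref{limit} we obtain
\[
\int_a^b\bigl(\mu(\xi(t))-\varphi(\xi(t))\bigr)\frac{dt}t\leq-r\log(1-a^2)
\]
for all $0<a\leq b<1$. By Lemma \ref{limit} the integrand is continuous and nonnegative. Letting $a\to0$ we see that it vanishes identically. Thus $\mu(n)=\varphi(n)\leq s(n)$. The last statement holds because generic forms have the minimal Hilbert function.
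\end{proof}

\begin{Corollary}
\label{main}
One has $s(n,\dd)=\mu(n,\dd)+o(r)$ for $n\leq(1-\eps)r$. If $K$ has characteristic $0$, then this holds uniformly for all $n<r$.
\end{Corollary}

\begin{proof}
The first statement combines Theorems \ref{upper} and \ref{lower}. For the second, set $\sigma=\sum_i(d_i-1)/2$. In characteristic $0$, multiplication by $x_1+\cdots+x_r$ on $K[x_1,\ldots,x_r]/(x_1^{d_1},\ldots,x_r^{d_r})$ is surjective onto all degrees greater than $\sigma$, see \cite{S}. Hence $s(n)\leq\sigma$ for all $n<r$.

Let $\eta>0$. By \eqref{mean} there is $t<1$ with $u_1(t)-u_e(t)\geq(e-1)/2-\eta$ for all $e\leq d$. Choose $0<\eps'<1$ with $\eps'u_1(t)\leq\eta$. For $(1-\eps')r\leq n<r$ we get
\[
\mu(n)\geq\Psi_n(t)\geq\sigma-2\eta r\geq s(n)-2\eta r.
\]
The remaining values of $n$ are covered by the first statement.
\end{proof}

\begin{Example}
\label{quadrics}
For $r$ quadrics one has $\xi(t)=4rt/(1+t)^2$, and therefore
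\[
\tau(n)=\frac{\sqrt r-\sqrt{r-n}}{\sqrt r+\sqrt{r-n}},\qquad\mu(n)=\frac12\bigl(\sqrt r-\sqrt{r-n}\,\bigr)^2.
\]
For $r=\alpha n$ this is the formula of the introduction.
\end{Example}

We turn to the Hilbert function. First we compare $\mu(n)$ with the place where Fr\"oberg's series $F_n(t)=\sum a_mt^m$ is truncated. The next lemma is a saddle point computation of the kind carried out in \cite{BFSY}. We include a proof because we need it uniformly in $m$ and $\dd$. For $0<m\leq\mu(n)$ let $t_m$ be the solution of $\Psi_n(t)=m$ in $(0,\tau(n)]$. It is the point of this interval where $F_n(t)t^{-m}$ is minimal.

\begin{Lemma}
\label{saddle}
Let $\eps r\leq n\leq(1-\eps)r$ with $r$ large.
\begin{itemize}
\item[(a)] If $1\leq m\leq\mu(n)-\eps r$, then $a_m>0$ and
\[
\log a_m=\log\bigl(F_n(t_m)t_m^{-m}\bigr)+o(r).
\]
\item[(b)] One has $a_m<0$ for some $m\leq\mu(n)+\eps r$.
\end{itemize}
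\end{Lemma}

\begin{proof}
We first show that for $z=t\exp(\ii\theta)$ with $0<t<1$ one has
\begin{equation}
\label{modulus}
|F_n(z)|\leq F_n(t)\,(1+X)^{-(n-\xi(t))/2},\quad\text{where}\quad X=4v_1(t)\sin^2\frac\theta2.
\end{equation}
For $e\geq2$ consider the function
\[
g(y)=\frac{e^2}{\sin^2ey}-\frac1{\sin^2y}=\sum_{k=1}^{e-1}\frac1{\sin^2(y+k\pi/e)}.
\]
It is even, it is convex on $(-\pi/e,\pi/e)$, and the first expression shows that $g(y)\geq g(\pi/2e)$ for $\pi/2e\leq y\leq\pi/2$. So $g(y)\geq g(0)$ for real $y$. The second expression shows that $|g(y)|\leq g(0)$ for purely imaginary $y$. Writing $v_e=v_e(t)$, we conclude that
\[
g(\theta/2)\geq g\bigl(\tfrac{\ii}2\log t\bigr)=4(v_1-v_e).
\]
Put $\gamma=v_e/v_1$ and $Y=4e^{-2}v_e\sin^2(e\theta/2)$. If $Y\neq 0$, then $g(\theta/2)=4v_e/Y-4v_1/X$. Hence in all cases $Y/(1+Y)\leq\gamma X/(1+X)$, and so
\[
\frac1{1+Y}\geq1-\gamma+\frac\gamma{1+X}\geq(1+X)^{-\gamma}.
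\]
Since $|1-z|^2=(1-t)^2(1+X)$ and $|1-z^e|^2=(1-t^e)^2(1+Y)$, this proves \eqref{modulus}.

In what follows $c$ denotes positive constants which depend only on $d$ and $\eps$. By \eqref{away} and the inequality $\xi(t)\leq d^2rt$ we have $c\leq\tau(n)\leq1-c$.

(a) Let $t=t_m$. Integrating \eqref{derivative} from $t$ to $\tau(n)$ gives $\eps r\leq\mu(n)-m=O(n-\xi(t))$. So $n-\xi(w)\asymp r$ for $w\leq t$. It follows that $m\asymp rt$ and that $V=t\Psi_n'(t)$ satisfies $V\asymp rt$. For $|\theta|\leq\pi$ we have
\[
\frac{F_n(z)z^{-m}}{F_n(t)t^{-m}}=\exp\bigl(-V\theta^2/2+O(V|\theta|^3)\bigr),
\]
and by \eqref{modulus} this quotient has absolute value at most $\exp(-cV\theta^2)$. We insert this in Cauchy's formula and rescale $\theta$ by $\sqrt V$. Dominated convergence gives
\[
a_m\sim\frac{F_n(t)t^{-m}}{\sqrt{2\pi V}}\quad\text{uniformly as}\quad m\to\infty.
\]
If $m$ stays bounded, then $a_m=n^m/m!+O(r^{m-1})$ is positive, and both logarithms in (a) are $O(\log r)$.

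(b) By \eqref{modulus} we have $|a_m|\leq F_n(\tau)\tau^{-m}$ for all $m$, where $\tau=\tau(n)$. Let $t=\tau\exp(-1/\sqrt r)$ and $p_m=a_mt^m/F_n(t)$. Since $\Psi_n\leq\mu(n)$, we get
\[
|p_m|\leq\exp\bigl(-(m-\mu(n))/\sqrt r\,\bigr).
\]
The $p_m$ have sum $1$, and their cumulants are $\kappa_j=(t\frac{d}{dt})^j\log F_n(t)$. By \eqref{derivative} we have $\kappa_2=O(\sqrt r)$, $\kappa_3\leq-cr$ and $\kappa_4=O(r)$. Hence the central moments $M_j=\sum_mp_m(m-\kappa_1)^j$ satisfy
\[
M_2=O(\sqrt r),\qquad|M_3|\geq cr,\qquad M_4=\kappa_4+3\kappa_2^2=O(r).
\]
The terms with $m>\mu(n)+\eps r$ contribute $o(1)$ to these sums. If all other $p_m$ were nonnegative, the Cauchy--Schwarz inequality would give $M_3^2=O(r^{3/2})$, a contradiction.
\end{proof}

So the socle degree predicted by Fr\"oberg's conjecture is $\mu(n)+o(r)$, and Corollary \ref{main} confirms this prediction. Below the socle degree we have:

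\begin{Theorem}
\label{hilbert}
Let $\eps r\leq n\leq(1-\eps)r$, and let $I\subset S$ be generated by generic forms of degrees $\dd$. Then for $1\leq m\leq\mu(n)-\eps r$ one has
\[
\log\dim_K(S/I)_m=\log a_m+o(r)=\log\bigl(F_n(t_m)t_m^{-m}\bigr)+o(r).
\]
\end{Theorem}

\begin{proof}
Fix $0<a<1$. By Lemma \ref{integral} and Theorem \ref{upper}, for $0<w\leq\tau(n)$ the number $\log(H_n(w)/F_n(w))$ lies between $0$ and $-r\log(1-a^2)+o(r)$. Since $a$ is arbitrary,
\begin{equation}
\label{series}
\log H_n(w)=\log F_n(w)+o(r)\quad\text{for}\quad0<w\leq\tau(n).
\end{equation}
Write $h_j=\dim_K(S/I)_j$. Since $h_m\leq H_n(t_m)t_m^{-m}$, the upper bound for $h_m$ follows from \eqref{series} and Lemma \ref{saddle}.

For the lower bound fix $0<\delta\leq\eps/4$, and set $w_i=t_{m+i\delta r}$ for $i=1,2,3$. Since $\Psi_n'=O(r)$ on $[0,\tau(n)]$, we have $w_i/w_{i+1}\leq1-c\delta$ for a constant $c>0$. Integrating $\Psi_n(w)\,dw/w$ gives
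\[
\frac{F_n(w_1)}{F_n(w_2)}\leq\Bigl(\frac{w_1}{w_2}\Bigr)^{m+\delta r},\qquad\frac{F_n(w_3)}{F_n(w_2)}\leq\Bigl(\frac{w_3}{w_2}\Bigr)^{m+3\delta r}.
\]
On the other hand,
\begin{align*}
\sum_{j\leq m}h_jw_2^j&\leq(w_2/w_1)^mH_n(w_1),\\
\sum_{j\geq m+4\delta r}h_jw_2^j&\leq(w_2/w_3)^{m+4\delta r}H_n(w_3).
\end{align*}
By \eqref{series} both sums are at most $(1-c\delta)^{\delta r}\exp(o(r))H_n(w_2)$. So for large $r$ there is $j$ with $m<j<m+4\delta r$ and $h_jw_2^j\geq F_n(w_2)\exp(-o(r))$. For this $j$ we get
\[
\log h_j\geq\log\bigl(F_n(w_2)w_2^{-m}\bigr)-o(r)\geq\log\bigl(F_n(t_m)t_m^{-m}\bigr)-o(r).
\]
Finally $h_j\leq h_m\dim_KS_{j-m}$, and $\log\dim_KS_{j-m}=O(r\delta\log(1/\delta))$. Letting $\delta\to0$ completes the proof.
\end{proof}

\begin{Remark}
\label{products}
All results so far remain true if the generic forms are replaced by products of generic linear forms. Such tuples are parametrized by an affine space, they include the tuples which start with $x_1^{d_1},\ldots,x_n^{d_n}$, and they are preserved by restriction and by tensor products. In Proposition \ref{key} one takes for $\mathcal G$ the tuples of products $\ell_1\cdots\ell_e$, where $\ell_j$ is a linear form of the $j$th factor. This suffices, because $\cont(P_1\cdots P_e)$ is generated by the values of $P_1\cdots P_e$ at $b_e$ distinct points of $K$.
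\end{Remark}

\section{Generic initial ideals of complete intersections}

In this section $K$ has characteristic $0$, and $I\subset S$ is generated by $n$ generic forms of degree $d$. So $r=n$ and $\dd=n\,(d)$, and the notation $H_k$, $F_k$, $s(k)$, $\mu(k)$, $\tau(k)$ refers to this list. Let $G=\Gin(I)$ be the generic initial ideal for the reverse lexicographic order with $x_1>\cdots>x_n$.

For a monomial $u$ let $m(u)$ be the largest index of a variable dividing $u$, and let $m_k(G)$ count the minimal generators $u$ of $G$ with $m(u)=k$. By \cite[Section 1 and Lemma 2.5]{CHH}, $m_k(G)$ is the generic annihilator number $\alpha_{n-k+1}(S/I)$. The following description is standard.

\begin{Lemma}
\label{generators}
Let $1\leq k\leq n$. The least power of $x_k$ in $G$ is $x_k^{s(k)+1}$. The minimal generators $u$ of $G$ with $m(u)=k$ have degree at most $s(k)+1$. Removing from $u$ its power of $x_k$ maps them bijectively onto the monomials in $x_1,\ldots,x_{k-1}$ outside $G$. In particular $m_k(G)=H_{k-1}(1)$.
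\end{Lemma}

\begin{proof}
The ideal $G$ is strongly stable, and $G+(x_{k+1},\ldots,x_n)$ has the same Hilbert function as the ideal generated by $I$ and $n-k$ generic linear forms, see \cite[Chapter 15]{Ei}. So $H_k$ counts the monomials in $x_1,\ldots,x_k$ outside $G$. Since $x_k^j\in G$ if and only if $(x_1,\ldots,x_k)^j\subset G$, the first two statements follow.

Let $v\notin G$ be a monomial in $x_1,\ldots,x_{k-1}$, and let $j$ be minimal with $vx_k^j\in G$. If $vx_k^j/x_i\in G$ for some $i<k$, then $vx_k^{j-1}\in G$ by strong stability, which is impossible. Hence $vx_k^j$ is a minimal generator. Every minimal generator with $m(u)=k$ arises in this way.
\end{proof}

We define two functions on $[0,1]$. For $x=v_d(t)/v_1(t)$ with $0<t<1$ set
\begin{align*}
\mu_d(x)&=x\,u_1(t)-u_d(t),\\
\lambda_d(x)&=\log(1-t^d)-x\log(1-t)-\mu_d(x)\log t.
\end{align*}
Since $1-x=O((1-t)^2)$, they extend continuously to $[0,1]$, with
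\[
\mu_d(0)=\lambda_d(0)=0,\qquad\mu_d(1)=\frac{d-1}2,\qquad\lambda_d(1)=\log d.
\]
For $0<k<n$ and $\tau=\tau(k)$ we have
\begin{equation}
\label{scaled}
\mu(k)=n\mu_d(k/n),\qquad\log\bigl(F_k(\tau)\tau^{-\mu(k)}\bigr)=n\lambda_d(k/n).
\end{equation}

\begin{Theorem}
\label{gin}
Let $d$ be fixed and $n\to\infty$. The following hold uniformly for $1\leq k<n$.
\begin{itemize}
\item[(a)] The least power of $x_k$ in $\Gin(I)$ has degree $n\mu_d(k/n)+o(n)$. No minimal generator $u$ with $m(u)=k$ has larger degree.
\item[(b)] $\log\alpha_{n-k+1}(S/I)=\log m_k(\Gin(I))=n\lambda_d(k/n)+o(n)$.
\item[(c)] Let $\eps n\leq k\leq(1-\eps)n$. Among the minimal generators $u$ with $m(u)=k$, the proportion of those of degree at most $n\mu_d(k/n)-\eps n$ is exponentially small in $n$.
\end{itemize}
\end{Theorem}

\begin{proof}
(a) This follows from Lemma \ref{generators} and Corollary \ref{main}.

(b) The number $H_k(1)$ is nondecreasing in $k$, and $\lambda_d$ is continuous. So by Lemma \ref{generators} it suffices to show that $n^{-1}\log H_k(1)\to\lambda_d(x)$ for fixed $x\in[0,1]$ and $k=\lceil xn\rceil$. At the endpoints this holds because $H_0(1)=1$ and $H_n(1)=d^n$.

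Let $0<x<1$ and $\tau=\tau(k)$. Then $H_k(1)\leq H_k(\tau)\tau^{-s(k)}$, and the upper bound follows from \eqref{series}, \eqref{scaled} and Corollary \ref{main}. For the lower bound, apply Theorem \ref{hilbert} in $k$ variables with $m=\lfloor\mu(k)-\delta n\rfloor$, where $\delta>0$ is small. It gives
\[
\log H_k(1)\geq\log\bigl(F_k(t_m)t_m^{-m}\bigr)-o(n).
\]
Now let first $n\to\infty$ and then $\delta\to0$. Then $t_m$ and $\tau$ have the same limit, so by \eqref{scaled} the right side, divided by $n$, tends to $\lambda_d(x)$.

(c) Set $m=\mu(k)-\eps n$ and $\tau=\tau(k-1)$. For large $n$ we have $m\leq\mu(k-1)-\eps n/2$. By Lemma \ref{generators}, \eqref{series} and \eqref{scaled}, the number of generators in question is at most
\[
H_{k-1}(\tau)\tau^{-m}\leq\exp\bigl(n\lambda_d(k/n)+o(n)\bigr)\,\tau^{\eps n/2}.
\]
By \eqref{away} the number $\tau$ stays away from $1$, and the assertion follows from (b).
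\end{proof}

The conjecture of Moreno-Soc\'ias \cite{M} says that the initial ideal of generic forms contains, with each minimal generator, all larger monomials of the same degree. By \cite{P} it implies Fr\"oberg's conjecture. It would force every minimal generator of $G$ with $m(u)=k$ to have degree between $s(k-1)+1$ and $s(k)+1$. Theorem \ref{gin} proves this up to $o(n)$ for almost all of these generators, when $k/n$ stays away from $0$ and $1$.

\begin{Example}
Let $d=2$ and $y=\sqrt{1-x}$. By Example \ref{quadrics} we have $\mu_2(x)=(1-y)^2/2$ and
\begin{align*}
\lambda_2(x)={}&(1+y^2)\log2+y^2\log y\\
&-\tfrac12(1+y)^2\log(1+y)-\tfrac12(1-y)^2\log(1-y).
\end{align*}
So for $k<n$ the least power of $x_k$ in the generic initial ideal of $n$ generic quadrics has degree $\frac12(\sqrt n-\sqrt{n-k}\,)^2+o(n)$.
\end{Example}

Conca, Herzog and Hibi \cite[Section 3]{CHH} observe that the generic initial ideal depends on the complete intersection, and they ask whether the monomial complete intersection gives the largest number of generators. By semicontinuity, the values in Theorem \ref{gin}(a) and (b) are lower bounds for every complete intersection of $n$ forms of degree $d$. By Remark \ref{products} they are also attained by products of generic linear forms.

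We do not know whether they are attained by $(x_1^d,\ldots,x_n^d)$. Its generic linear sections are generated by powers of linear forms, and Proposition \ref{key} does not apply to these, since it needs multilinear forms. Boij and Lundqvist \cite{BL} show that the Hilbert series of such a section of fixed codimension at least $2$ differs from Fr\"oberg's prediction for large $n$. It remains to decide whether the difference is visible on the scale of Theorem \ref{gin}.

\end{document}
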